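\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title[From the lattice log-gas to a Hamilton--Jacobi equation]{From the lattice log-gas to a nonlocal Hamilton--Jacobi equation at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22, 35R11, 35D40}
\keywords{Dyson exclusion process, log-gas, hydrodynamic limit, viscosity solutions, half Laplacian.}

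\begin{document}

\begin{abstract}
We study the Dyson exclusion process, a nearest-neighbor dynamics on a ring which is reversible for the lattice log-gas at inverse temperature $\beta$. For every $\beta>0$ and every initial profile, we prove that its height function converges on the Euler scale to the unique viscosity solution of a Hamilton--Jacobi equation driven by the half Laplacian. This limit was known only at the free-fermion point $\beta=2$. The Hamiltonian is the infinite-volume stationary current produced by a constant field. At low density it obeys a thermally activated form of Orowan's law.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the behavior as $L\to\infty$ of the following exclusion process. There are $N$ particles on the ring $\Z_L$, with occupation variables $\eta(x)\in\{0,1\}$, and the particle at $x$ jumps to $x\pm1$ at rate
\begin{equation}\label{rates}
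e^{\mp bE}\prod_{y\ne x,\ \eta(y)=1}\left|\frac{\sin\frac\pi L(x\pm1-y)}{\sin\frac\pi L(x-y)}\right|^{b},\qquad b:=\frac\beta2 .
\end{equation}
Here $\beta>0$ is the inverse temperature and $E\in\R$ is a constant field, which pushes the particles to the left when it is positive. For $E=0$ the process is reversible with respect to the lattice log-gas
$$Q_\beta(\eta)\propto\prod_{x<y,\ \eta(x)=\eta(y)=1}\Big|\sin\frac\pi L(x-y)\Big|^\beta .$$
We call it the Dyson exclusion process, the name used in \cite{zds} for $\beta=2$.

We describe a configuration by a height function $h:\Z\to\Z$ with $h(x)-h(x-1)=\eta(x)$. The value $h(x)$ increases by one when a particle jumps from $x+1$ to $x$, and decreases by one at the opposite jump. For $p=N/L$, let $v_L(p,E)$ be the stationary net current to the left across a bond. Define
\begin{equation}\label{vpm}
v^+(p,E):=\limsup v_L(p',E'),\qquad v^-(p,E):=\liminf v_L(p',E'),
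\end{equation}
where the limits are taken as $L\to\infty$, $p'\to p$ and $E'\to E$. Our first result gives the thermodynamic limit of the current.

\begin{thm}\label{thmflux}
Let $\beta>0$. The functions $v^\pm$ are locally bounded on $[0,1]\times\R$ and non-decreasing in $E$, and
\begin{equation}\label{graph}
v^-(p,E)\le v^+(p,E)\le v^-(p,E')\qquad\text{whenever }E<E'.
\end{equation}
Hence, for each $p$, they have a common value $v(p,E)$ for all but countably many $E$. Moreover:
\begin{enumerate}
\item[(i)] $|v^\pm(p,E)|\le C|E|$ for $|E|\le1$, so that $v(p,0)=0$;
\item[(ii)] $v^\pm(p,E)/p\to2\sinh(bE)$ as $p\to0$, locally uniformly in $E$;
\item[(iii)] for $0<p<1$ there is $c_p>0$ such that
$c_pe^{bE}-Ce^{-bE}\le v^\pm(p,E)\le Ce^{bE}$;
\item[(iv)] if $\beta=2$, then $v(p,E)=\frac2\pi\sin(\pi p)\sinh E$.
\end{enumerate}
\end{thm}

Fix $\bar\rho\in(0,1)$. Let $\mathcal U$ be the set of Lipschitz functions $f$ on $\R$ with $0\le f'\le1$ and $f(x+1)=f(x)+\bar\rho$. The macroscopic equation is
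\begin{equation}\label{limit}
\begin{cases}
\partial_tu=v\big(\partial_xu,\,E+\I[u]\big)&\text{in }(0,+\infty)\times\R\\
u(0,\cdot)=u_0&\text{on }\R,
\end{cases}
\end{equation}
where
$$\I[f](x):=\int_0^\infty\frac{f(x+z)+f(x-z)-2f(x)}{z^2}\,dz=-\pi(-\Delta)^{\frac12}f(x).$$
It is understood in the viscosity sense, with $v^+$ for subsolutions and $v^-$ for supersolutions (Definition \ref{defvisc}). The hydrodynamic limit reads as follows.

\begin{thm}\label{mainthm}
Let $\beta>0$ and $u_0\in\mathcal U$. Let $E=0$, or more generally let $E$ satisfy $v^+(\bar\rho,E)=v^-(\bar\rho,E)$. Then \eqref{limit} has a unique viscosity solution $u$. If the initial heights on $\Z_L$ satisfy $L^{-1}h_0(\lfloor Lx\rfloor)\to u_0(x)$ uniformly on $[0,1]$, then for every $T>0$
$$\sup_{t\le T,\ x\in[0,1]}\big|L^{-1}h_{Lt}(\lfloor Lx\rfloor)-u(t,x)\big|\to0\quad\text{in probability.}$$
\end{thm}

\begin{rem}
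The initial data need not be in local equilibrium, and may contain empty and fully packed regions. For the reversible process $E=0$, there is no condition on $\beta$ or $\bar\rho$.
\end{rem}

\begin{rem}
For $\beta\ne2$ we have no closed formula for $v$. We do not prove that $v$ is continuous at non-zero fields, nor that it is positive for small positive fields at intermediate densities. Theorem \ref{mainthm} needs neither property.
\end{rem}

Formally, the density $\rho=\partial_xu$ solves
$$\partial_t\rho+\partial_x\,v(\rho,\pi\mathcal H\rho-E)=0,\qquad \mathcal H\rho(x):=PV\int_0^1\rho(y)\cot\pi(x-y)\,dy .$$
By (ii), a dilute particle moves at a speed that depends only on the total field it feels. In the theory of dislocations this is Orowan's law, here with an Arrhenius mobility.

\subsection{The free-fermion case ($\beta=2$)}
For $\beta=2$ and $E=0$, the process is the ground-state transform of the XX spin chain. It was introduced by Spohn \cite{spohn} as a model for steps on a crystal surface. Zahra, Dubail and Sch\"utz \cite{zds} conjectured that its macroscopic current is proportional to $\sin(\pi\rho)\sinh(\pi\mathcal H\rho)$. Offret \cite{offret} derived this law for the jump chain of the process, by diagonalizing it with Schur polynomials. That method is specific to $\beta=2$, where the total jump rate does not depend on the configuration. To our knowledge, no hydrodynamic limit for \eqref{rates} was known at any other $\beta$.

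\subsection{Brief review of the literature}
The large-scale limit of the log-gas on the real line is classical \cite{rs}, and is treated by viscosity methods in \cite{bdll}. There the interaction between close particles leaves no trace in the limit. On the lattice at positive density it contributes to the rates at leading order. Limit theorems for all $\beta$ are known for the Jack deformations of non-intersecting walks \cite{huang,gh,guh}. These are different, integrable processes, whose particles live on shifted lattices.

Parallel dislocations repel each other through the same logarithmic potential. Nonlocal Hamilton--Jacobi equations have been derived from their deterministic dynamics in \cite{fim}, and from the Peierls--Nabarro model in \cite{mp,ps}. For order-preserving particle systems with finite range and bounded rates, Euler limits that need no formula for the invariant measures are proved in \cite{rez,bgrs}. The rates \eqref{rates} have infinite range and are unbounded: the end particle of a packed block of length $n\le L/2$ jumps at a rate of order $n^b$.

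Several of our tools are borrowed. The convergence argument follows the perturbed test function method \cite{evans} and the theory of monotone schemes \cite{bs}. As in \cite{ps}, we test only at non-degenerate slopes and reach general data through strictly increasing approximations. Variance bounds of the type used in Proposition \ref{propflat} are known for monotone growth models \cite{chat}, and the passage from fluctuation bounds to convergence of means is in the spirit of \cite{ac}. Lemma \ref{lemkerov} rests on a periodic form of Kerov's transition measure \cite{kerov}. The new ingredients are Lemmas \ref{lemint} and \ref{lemprop}, which replace boundedness of the rates and finite speed of propagation.

\subsection{Organization of the paper}
Section \ref{secstrategy} outlines the argument, and Section \ref{secprelim} collects basic facts about the process. In Section \ref{secapprox} we approximate the dynamics locally by that of a smaller ring. Theorems \ref{thmflux} and \ref{mainthm} are proved in Sections \ref{secflux} and \ref{secmain}. Three lemmas are proved at the end, in Section \ref{seclemmas}.

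\subsection{Notations}
Constants $C,c>0$ depend only on $\beta$ and on the parameter $K$ of the statement at hand, unless a subscript says otherwise. The \emph{slope} of a height function on $\Z_L$ is $p=N/L$. We write $\Delta f(x)=f(x+1)+f(x-1)-2f(x)$ on $\Z$ and $\bar h_t=\EE h_t$. The generator of the process is $\LL$. Sums over $x$ with no stated range run over one period.

\section{Strategy and heuristic of the proofs}\label{secstrategy}

This section is informal, and nothing in it is used later.

\subsection{The limit equation}
The logarithm of a jump rate is given by a discrete half Laplacian of $h$. Near a macroscopic point, the distant particles contribute the constant field $\I[u]$. The close ones should behave like a gas of density $\partial_xu$ driven by $E+\I[u]$. This suggests \eqref{limit}. To prove it, we compare the process in a window of size $\ell\ll L$ with a driven process on $\Z_\ell$, over a time $\tau\ll\ell$. Both $\ell$ and $\tau$ are powers of $L$ close to $1$. The same comparison, between rings of comparable sizes, shows that $v_L$ converges.

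\subsection{Control of the rates}
The energy inequality of the log-gas gives only logarithmic uniform integrability of the rates, and we need a power. For each level $k$ we consider the energy that can be released by upward moves made under a field larger than $k$. It is the value of an obstacle problem. An exponentially weighted integral of these energies is a Lyapunov function, which bounds a moment of order $1+\theta$ of the rates. This is enough for the height to concentrate around its mean.

\subsection{Control of the propagation}
We must also show that the boundary of the window has little influence on its center. A perturbation of height $m$ travels inward as $m$ fronts, one for each level. We charge the motion of these fronts to jumps that occur in a sparse set. Such jumps are few, by the moment bound.

\section{Preliminary results}\label{secprelim}

\subsection{The rates in terms of the height}
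Let $J(y)=-\log(1-y^{-2})$ for $|y|\ge2$ and $J(y)=0$ for $|y|\le1$. Then $J_0:=\sum_{y\in\Z}J(y)=2\log2$, $J(y)\le2y^{-2}$ and $y^2J(y)\to1$ at infinity. If $f$ is the sum of an affine and a bounded function, set
$$\J f(x):=\sum_{y\ge2}J(y)\big(f(x+y)+f(x-y)-2f(x)\big).$$
Summation by parts gives
\begin{equation}\label{sbp}
\sum_{k\ge1}\big(\eta(x+1+k)-\eta(x-k)\big)\log\frac{k+1}{k}=\J h(x)-\Delta h(x)\log2 .
\end{equation}
The move $h(x)\to h(x)\pm1$ is possible exactly when $\Delta h(x)=\pm1$. In that case, by Euler's product for the sine, the exponential of $\pm$ the left-hand side of \eqref{sbp} is $\kappa_L:=\frac L\pi\sin\frac\pi L$ times the product of sine ratios in \eqref{rates}. The factor $\kappa_L$ comes from the periodic images of the jumping particle.

From now on we multiply all rates by $\kappa_L^b$. Since $\kappa_L\to1$, this affects neither theorem. The move $h(x)\to h(x)\pm1$ then has rate
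\begin{equation}\label{cpm}
c^\pm(h,x)=2^{-b}\,\one\{\Delta h(x)=\pm1\}\,e^{\pm b(\J h(x)+E)},
\end{equation}
and $v_L=\lim_{t\to\infty}\bar h_t(0)/t$. The maps $h(x)\mapsto-h(-x)$ and $h(x)\mapsto x-h(x)$ exchange upward and downward moves and reverse $E$. In particular
\begin{equation}\label{sym}
v_L(p,E)=-v_L(p,-E)=v_L(1-p,E).
\end{equation}

\subsection{Coupling and comparison}
Attach to each site $x$ of the ring two independent Poisson processes $\omega_x^\pm$ of unit intensity on $(0,\infty)^2$. At a point $(t,a)\in\omega^\pm_x$, change $h$ by $\pm1$ on $x+L\Z$ if $a\le c^\pm(h_{t-},x)$. We call $a$ the \emph{mark} of the point. The next lemma is immediate from \eqref{cpm}.

\begin{lem}\label{lemorder}
Consider two height functions $h,h'$, possibly on different rings, with fields $E,E'$. Suppose that $h(x)=h'(x)$, $h(x\pm1)\le h'(x\pm1)$ and $\J h(x)+E\le\J h'(x)+E'$. Then $c^+(h,x)\le c^+(h',x)$ and $c^-(h,x)\ge c^-(h',x)$. Hence a common Poisson point at $x$ cannot produce $h(x)>h'(x)$.
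\end{lem}

Consequently, if two processes on the same ring have the same slope and the same noise, and $E\le E'$, then
\begin{equation}\label{order}
t\mapsto\max(h_t-h_t')\quad\text{is non-increasing.}
\end{equation}
In particular $v_L$ is non-decreasing in $E$.

\begin{lem}\label{lemspeed}
Let $\lambda:=bJ_0$. Suppose that $\varphi-h_0$ is $L$-periodic and $\J\varphi+E\le K$, and let $V:=\lambda^{-1}(e^\lambda-1)e^{bK}$. Then, for $a>0$,
$$\PP\big(\exists t:\ \max(h_t-\varphi)>\max(h_0-\varphi)+Vt+a\big)\le Le^{-\lambda a}.$$
The symmetric bound for $\varphi-h_t$ holds if $\J\varphi+E\ge-K$.
\end{lem}

\begin{proof}
For periodic $\psi$, Jensen's inequality with the weights $J(y)/J_0$ gives
\begin{equation}\label{jensen}
\sum_xe^{\lambda\psi(x)}e^{b\J\psi(x)}\le\sum_x\sum_{y\in\Z}\frac{J(y)}{J_0}e^{\lambda\psi(x+y)}=\sum_xe^{\lambda\psi(x)}.
\end{equation}
Take $\psi=h-\varphi$ and $Z=\sum_xe^{\lambda\psi(x)}$. Since $c^+\le e^{bK}e^{b\J\psi}$, we get $\LL Z\le\lambda VZ$. Apply the maximal inequality to the supermartingale $e^{-\lambda Vt}Z_t$.
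\end{proof}

\subsection{The field at the corners}
The next lemma bounds the field at all sites by its values at the sites which can move up.

\begin{lem}\label{lemkerov}
Let $h$ have slope $p$, and let $F=\J h$ and $S=\{x\in\Z_L:\Delta h(x)=1\}$. Then
\begin{align}
\sum_{x\in S}\tfrac12e^{F(x)}&=\frac L\pi\sin(\pi p),\label{mass}\\
\sum_xe^{qF(x)}&\le C_qL&&\text{if }0<q<1,\label{kolm}\\
\sum_xe^{qF(x)}&\le\frac{C_{q_0}}{(q-1)^{q}}\Big(L+\sum_{x\in S}e^{qF(x)}\Big)&&\text{if }1<q\le q_0.\label{riesz}
\end{align}
\end{lem}

\begin{proof}
Consider the $L$-periodic meromorphic function
$$G(z)=\prod_{y\in\Z_L,\ \eta(y)=1}\frac{\sin\frac\pi L(z-y-1)}{\sin\frac\pi L(z-y)} .$$
Its poles are the points $x+1$ with $x\in S$. By \eqref{sbp}, the residues are $-\mu_x$, where $\mu_x=\frac12e^{F(x)}$. Also $G(\pm i\infty)=e^{\pm i\pi p}$. Liouville's theorem gives \eqref{mass} and
$$G(z)=\cos(\pi p)+\frac\pi L\sum_{x\in S}\mu_x\cot\frac\pi L(x+1-z).$$
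So $\operatorname{Im}G(\cdot+i)$ is a non-negative Poisson integral, and for $q>1$
$$\int_0^L\big(\operatorname{Im}G(\xi+i)\big)^q\,d\xi\le C^q\sum_{x\in S}\mu_x^q .$$

By Euler's product, $\log|G(\xi+i)|$ is the symmetric sum over $y\in\Z$ of $\eta(y)\log|(\xi+i-y-1)/(\xi+i-y)|$. For $|\xi-x|\le1$, its terms differ from the corresponding terms of \eqref{sbp} by $O((1+|y-x|)^{-2})$. Thus $\big|\log|G(\xi+i)|-F(x)\big|\le C$, and it is enough to bound $\int_0^L|G(\xi+i)|^qd\xi$.

For $q>1$ we use M. Riesz's theorem: the conjugate function operator on $L^q$ of the circle has norm at most $Cq^2/(q-1)$ \cite[Chapter VII]{zyg}. This gives \eqref{riesz}. For $q<1$, since $\arg G\in[0,\pi]$, we have $\cos(q\pi/2)|G|^q\le\operatorname{Re}(e^{-iq\pi/2}G^q)$. The mean of the right-hand side over a period is its value at $i\infty$, which is at most $1$. This gives \eqref{kolm}.
\end{proof}

\subsection{Viscosity solutions}
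By \eqref{vpm}, $v^+$ is upper semicontinuous and $v^-$ is lower semicontinuous.

\begin{de}\label{defvisc}
Let $u$ be continuous on $[0,\infty)\times\R$, with $u(t,\cdot)\in\mathcal U$ for all $t$. A test function is a $C^2$ function $\Phi$ such that $\Phi(t,x)-\bar\rho x$ is $1$-periodic in $x$. We call $u$ a \emph{subsolution} if
$$\partial_t\Phi\le v^+\big(\partial_x\Phi,E+\I[\Phi]\big)\quad\text{at }(t_0,x_0)$$
whenever $t_0>0$ and $u-\Phi$ attains at $(t_0,x_0)$ its maximum over $I\times\R$, for some open interval $I\ni t_0$. \emph{Supersolutions} are defined with minima, $v^-$ and the reverse inequality. A \emph{solution} is both.
\end{de}

Let $\I_r$ denote the integral defining $\I$, restricted to $z>r$. Suppose that a $C^2$ function $\phi$ touches a subsolution $u$ from above at $(t_0,x_0)$, in a neighborhood of radius $r<1/2$. Then the inequality above holds for $\phi$, with $\I[\Phi]$ replaced by $(\I-\I_r)[\phi]+\I_r[u]$. This localization is standard \cite{bi}. One makes the contact strict, glues $\phi$ near the point to a smooth majorant uniformly close to $u$, and uses that $v^+$ is monotone and upper semicontinuous. The same applies to supersolutions.

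\section{Local approximation by a smaller ring}\label{secapprox}

\subsection{Moments of the rates and fluctuations}

\begin{lem}\label{lemint}
There is $\theta\in(0,1]$, depending only on $\beta$, such that if $|E|\le K$ and $|\J h_0|\le K$, then for all $T>0$
$$\EE\int_0^T\sum_x(c^++c^-)(h_t,x)^{1+\theta}\,dt\le CLT .$$
\end{lem}

The proof is in Section \ref{seclemmas}. From now on we fix
$$\gamma:=\frac\theta{1+\theta},\qquad\ep:=\frac\gamma{40}.$$

\begin{prop}\label{propflat}
If $|E|\le K$, $|\J h_0|\le K$ and $t\le KL$, then
$$\EE\|h_t-\bar h_t\|_\infty\le CL^{1-10\ep}.$$
If moreover $h_0(x)=\lfloor px\rfloor$, then
\begin{equation}\label{planar}
|\bar h_t(0)-t\,v_L(p,E)|\le CL^{1-10\ep}.
\end{equation}
\end{prop}

\begin{proof}
Let $B=L^{1-\gamma}$, and divide $[0,t]$ into $\lceil Bt\rceil$ equal intervals $[t_{j-1},t_j]$. Put $d_j=\|h_{t_j}-h_{t_{j-1}}\|_\infty$. By \eqref{order}, resampling the noise in the $j$-th interval changes $h_t(x)$ by at most $d_j+d_j'$, where $d_j'$ has the law of $d_j$. The Efron--Stein inequality bounds the variance by half the sum of the mean squares of these changes. Hence $\operatorname{Var}h_t(x)\le2\sum_j\EE d_j^2$.

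Consider the $j$-th interval. Let $n_j$ be the largest number, over all sites, of Poisson points with mark at most $B$. Then $\EE n_j^2\le C\log^2L$. Let $m_j$ be the total number of jumps caused by marks larger than $B$. The function $h_{t_j}-h_{t_{j-1}}$ is $1$-Lipschitz. So a site at distance $y$ from a point where $d_j$ is attained makes at least $d_j-n_j-y$ such jumps. If $d_j\le L/2$, summing over these sites gives $(d_j-n_j)_+^2\le m_j$.

The oscillation of $h(x)-px$ is at most $L/4$, so Lemma \ref{lemspeed} with $\varphi=px$ gives $\EE[d_j^2;\,d_j>L/2]\le Ce^{-cL}$. By Lemma \ref{lemint}, $\sum_j\EE m_j\le CB^{-\theta}L^2$. Altogether,
$$\operatorname{Var}h_t(x)\le CBL\log^2L+CB^{-\theta}L^2\le CL^{2-\gamma}\log^2L .$$
Since $h_t-\bar h_t$ is $1$-Lipschitz, sampling it on a grid of spacing about $A=L^{1-\gamma/4}$ yields
$$\EE\|h_t-\bar h_t\|_\infty\le CA+C\big((L/A)\,L^{2-\gamma}\log^2L\big)^{1/2}\le CA .$$
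This is the first claim.

Let now $h_0=\lfloor px\rfloor$. For every $x$, the function $h_0(\cdot+x)-h_0(x)$ is within $1$ of $h_0$. By \eqref{order} and translation invariance, $|\bar h_t(x)-h_0(x)-\bar h_t(0)|\le1$. Hence $\EE\max(h_t-h_0)\le\bar h_t(0)+CA$. The Markov property and \eqref{order} then give $\bar h_{s+t}(0)\le\bar h_s(0)+\bar h_t(0)+CA$ for all $s$. Iterating, we get $tv_L\le\bar h_t(0)+CA$. The reverse bound is proved in the same way.
\end{proof}

\subsection{Comparison in a window}
To a ring size $\ell$ we associate
$$M:=\ell^{\ep},\qquad\tau:=\frac\ell M,\qquad\zeta=\zeta_\ell:=M^{-\gamma/4}.$$
The next lemma says that a perturbation of height $O(\tau)$ at distance of order $\ell$ is hardly felt during a time $\tau$. It is also proved in Section \ref{seclemmas}.

\begin{lem}\label{lemprop}
Let $g,g'$ be processes on $\Z_\ell$ with the same slope and the same noise, and with fields $E$ and $E+\zeta$. Assume that $|E|$, $|\J g_0|$ and $|\J g_0'|$ are at most $K$. Assume that $g_0\le g_0'$ on $[-\ell/10,\ell/10]$, and that $g_0\le g_0'+m$ everywhere, for a positive integer $m\le K\tau$. Then, for $\ell\ge\ell_0(K)$,
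$$\EE\big(g_\tau(0)-g_\tau'(0)\big)_+\le\zeta\tau .$$
\end{lem}

Both theorems will follow from the next estimate.

\begin{prop}\label{propstep}
Let $\ell_0(K)\le\ell\le L\le\ell^2$, $|E|\le K$ and $p\in\ell^{-1}\Z\cap[1/K,1-1/K]$. Let $h$ be the process on $\Z_L$ with field $E$. Suppose that $\varphi\ge h_0$, that $\varphi-h_0$ is $L$-periodic, and that
$$|\J\varphi|\le K,\qquad|\Delta\varphi|\le\frac1{\ell M^2},\qquad|\varphi(1)-\varphi(0)-p|\le\frac1{M^2}.$$
Let $F_0:=\max_{|x|\le\ell}\J\varphi(x)$. Then
$$\bar h_\tau(0)\le\varphi(0)+\tau\,v_\ell(p,E+F_0+2\zeta)+C\zeta\tau .$$
\end{prop}

\begin{proof}
Subtracting an integer, we may assume that $|\varphi(0)|\le1$. On the window $W=\Z\cap(-\ell/2,\ell/2]$ we then have $|\varphi(x)-px|\le\tau/M+1$.

Let $V$ be the speed of Lemma \ref{lemspeed} for the bound $2K+J_0+2$. Set $m=\lceil5V\tau\rceil$ and $a=\lceil\tau/M\rceil+2$. Fix a smooth $1$-periodic $\chi$ with values in $[0,1]$, equal to $0$ on $[-\frac1{10},\frac1{10}]$ and to $1$ on $[\frac15,\frac45]$. Define
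$$g_0(x)=\lfloor px+m\chi(x/\ell)\rfloor+a,\qquad g_0'(x)=\lfloor px\rfloor+a .$$
Since $m/\ell\to0$, for large $\ell$ these are height functions on $\Z_\ell$ with $|\J g_0|,|\J g_0'|\le J_0+1$. Run $g$ with field $E+F_0+\zeta$ and $g'$ with field $E+F_0+2\zeta$. Both use the Poisson processes that drive $h$ on $W$.

Let $\mathcal A$ be the event that $h_t\le\varphi+2V\tau$ and $|g_t-g_0|\le2V\tau$ for all $t\le\tau$. By Lemma \ref{lemspeed}, $\PP(\mathcal A^c)\le3\ell^2e^{-\lambda V\tau}$. We claim that
\begin{equation}\label{window}
h_t\le g_t\quad\text{on }W\text{ for all }t\le\tau,\text{ on the event }\mathcal A.
\end{equation}
This holds at $t=0$. By the choice of $m$, it holds at all times where $|x|\ge\ell/5$. So a first violation would occur at a site with $|x|<\ell/5$. Just before it, $h(x)=g(x)$ and $h\le g$ within distance $\ell/4$ of $x$. Moreover $h(z)-g(z)\le\varphi(z)-pz+C\tau$ for all $z\in\Z$. Therefore
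\begin{align*}
\J(h-g)(x)&\le\sum_{y>\ell/4}J(y)\big(\varphi(x+y)+\varphi(x-y)-2px+C\tau\big)\\
&\le\sum_{y>\ell/4}J(y)\big(\varphi(x+y)+\varphi(x-y)-2\varphi(x)\big)+\frac CM\\
&\le\J\varphi(x)+\frac CM\le F_0+\zeta .
\end{align*}
In the last line we restored the terms with $y\le\ell/4$, whose sum is $O(M^{-2})$ by the bound on $\Delta\varphi$. Lemma \ref{lemorder} now excludes the violation, and \eqref{window} follows.

By Lemma \ref{lemspeed}, $(h_\tau(0)-g_\tau(0))_+$ has second moment $O(\tau^2)$. So the event $\mathcal A^c$ contributes at most $1$ to its mean. Using \eqref{window}, Lemma \ref{lemprop} and \eqref{planar}, we obtain
\begin{align*}
\bar h_\tau(0)&\le\EE g_\tau(0)+1\le\EE g_\tau'(0)+\zeta\tau+1\\
&\le\tau v_\ell(p,E+F_0+2\zeta)+a+C\ell^{1-10\ep}+\zeta\tau+1 .
\end{align*}
All the error terms are $O(\zeta\tau)$.
\end{proof}

\section{Proof of Theorem \ref{thmflux}}\label{secflux}

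Lemma \ref{lemspeed} with $\varphi=px$ gives $-Ce^{-bE}\le v_L\le Ce^{bE}$. So $v^\pm$ are locally bounded, and they inherit the monotonicity of $v_L$. The following lemma is proved in Section \ref{seclemmas}.

\begin{lem}\label{lemdilute}
As $p\to0$, $v_L(p,E)=p\,(2\sinh(bE)+o(1))$, uniformly in $L$ and in $|E|\le K$.
\end{lem}

It gives (ii). Together with \eqref{sym}, it also shows that $v^\pm=0$ at $p=0$ and at $p=1$.

\medskip
\noindent\emph{Proof of \eqref{graph}.}
It remains to treat $0<p<1$. Let densities vary in a compact subset of $(0,1)$ and fields in a bounded set. Suppose first that $\ell\le L\le2\ell$, $p_0\in\ell^{-1}\Z$, $p'\in L^{-1}\Z$ and $|p'-p_0|\le M^{-2}$. Proposition \ref{propstep} with $\varphi=p'x$ and $h_0=\lfloor p'x\rfloor$, combined with \eqref{planar} on $\Z_L$, gives
$$v_L(p',E)\le v_\ell(p_0,E+2\zeta_\ell)+C\zeta_\ell .$$
Now let $L\ge\ell$ be arbitrary and $|p'-p_0|\le\frac12M^{-2}$. Apply this inequality along the sizes $2^j\ell\le L$, with intermediate densities within $1/(2^j\ell)$ of $p'$. Since $\sum_j\zeta_{2^j\ell}\le C\zeta_\ell$, we obtain the upper bound in
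\begin{equation}\label{cauchy}
v_\ell(p_0,E-C\zeta_\ell)-C\zeta_\ell\le v_L(p',E)\le v_\ell(p_0,E+C\zeta_\ell)+C\zeta_\ell .
\end{equation}
The lower bound follows from \eqref{sym}.

Given $E<E'$, take $\ell$ large and $p_0$ within $1/\ell$ of $p$. Passing to the limit in \eqref{cauchy} with $\ell$ fixed, we get
$$v^+(p,E)\le v_\ell\Big(p_0,\frac{E+E'}2\Big)+C\zeta_\ell\le v^-(p,E')+2C\zeta_\ell .$$
Letting $\ell\to\infty$ proves \eqref{graph}. It follows that $v^+=v^-$ at every continuity point of the monotone function $v^-(p,\cdot)$.

\medskip
\noindent\emph{Proof of (i).}
Let $|E|\le2$ and let $P$ be the stationary law on particle configurations. For an upward move $e=(\eta,\eta')$, let $A_e^+$ and $A_e^-$ be the stationary fluxes from $\eta$ to $\eta'$ and back. Then $\sum_e(A_e^+-A_e^-)=Lv_L$. Letting $T\to\infty$ in Lemma \ref{lemint} gives $\sum_e(A_e^++A_e^-)\le CL$.

With $f=\log(P/Q_\beta)$ we have $\log(A_e^+/A_e^-)=2bE+f(\eta)-f(\eta')$. Since $\LL f$ has mean zero under $P$,
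$$\sum_e(A_e^+-A_e^-)\log\frac{A_e^+}{A_e^-}=2bE\,Lv_L .$$
We use $(s-t)\log(s/t)\ge2(s-t)^2/(s+t)$ and the Cauchy--Schwarz inequality. This gives $(Lv_L)^2\le CL\cdot bELv_L$, that is, $|v_L|\le C|E|$.

\medskip
\noindent\emph{Proof of (iii).}
Only the lower bound remains. Let $\psi=h-px$ and $Z=\sum_xe^{-\lambda\psi(x)}$, and let $S$ be as in Lemma \ref{lemkerov}. From any site outside $S$, a block of particles or of holes leads to a site of $S$, and $\psi$ drops by at least $\min(p,1-p)$ at each step. Hence $\sum_Se^{-\lambda\psi}\ge c_pZ$.

By \eqref{jensen}, $\sum_xe^{-\lambda\psi}e^{-b\J h}\le Z$. The Cauchy--Schwarz inequality then gives $\sum_Se^{-\lambda\psi}e^{b\J h}\ge c_p^2Z$. So, with a new constant $c_p$,
$$\LL Z\le-\lambda(c_pe^{bE}-Ce^{-bE})Z .$$
The claim follows from $-\lambda\bar h_t(0)\le\log\EE Z_t$. The constant $c_p$ is locally uniform in $p$.

\medskip
\noindent\emph{Proof of (iv).}
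If $b=1$, then \eqref{mass} and its reflection give $\sum_xc^\pm(h,x)=\frac L\pi\sin(\pi p)e^{\pm E}$ for every $h$.
\qed

\section{Proof of Theorem \ref{mainthm}}\label{secmain}

\subsection{Comparison principle for \eqref{limit}}

\begin{prop}\label{propcomp}
Assume that $v^+(\bar\rho,E)=v^-(\bar\rho,E)$. If $u$ is a subsolution, $w$ is a supersolution and $u(0,\cdot)\le w(0,\cdot)$, then $u\le w$.
\end{prop}

\begin{proof}
Suppose not. Then, for some $T$ and for small $\kappa,\alpha>0$, the function
$$u(t,x)-w(s,y)-\frac{(x-y)^2+(t-s)^2}{2\alpha}-\frac\kappa{T-t}-\frac\kappa{T-s}$$
attains a positive maximum over $[0,T)^2\times\R^2$ at a point with $t,s>0$. Let $p=(x-y)/\alpha$, which belongs to $[0,1]$. Subtracting the two localized viscosity inequalities gives, for all small $r$,
\begin{equation}\label{doubling}
\frac{2\kappa}{T^2}\le v^+\Big(p,E+\frac r\alpha+\I_r[u](t,x)\Big)-v^-\Big(p,E-\frac r\alpha+\I_r[w](s,y)\Big).
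\end{equation}
By maximality,
$$d(z):=u(t,x+z)-w(s,y+z)-u(t,x)+w(s,y)\le0 .$$

If $d\not\equiv0$, then $\I_r[u](t,x)-\I_r[w](s,y)<-2r/\alpha$ for small $r$. By \eqref{graph}, the right-hand side of \eqref{doubling} is then non-positive, a contradiction.

If $d\equiv0$, then $(t,x+z,s,y+z)$ is a maximum point for every $z$. So $u(t,\cdot)$ is touched from above at every point by a parabola of slope $p$. It is therefore affine, and $p=\bar\rho$. Then $w(s,\cdot)$ is affine too, and both terms $\I_r$ vanish. Letting $r\to0$ in \eqref{doubling} gives $2\kappa/T^2\le v^+(\bar\rho,E)-v^-(\bar\rho,E)=0$, again a contradiction.
\end{proof}

\subsection{Smooth non-degenerate data}
The hypothesis of the theorem implies that $N/L\to\bar\rho$. If $f(x)-\bar\rho x$ is $1$-periodic, write
$$f_L(x):=Lf(x/L)+(N/L-\bar\rho)x .$$
For $f\in C^2$, convergence of Riemann sums gives
\begin{equation}\label{riemann}
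\max_{x\in\Z}\big|\J f_L(x)-\I[f](x/L)\big|\to0,
\end{equation}
uniformly for $f$ in compact subsets of $C^2$.

Assume for now that $u_0\in C^2$, that $\delta<u_0'<1-\delta$ for some $\delta>0$, and that $h_0=\lfloor(u_0)_L\rfloor$. Then $\J h_0$ is bounded uniformly in $L$. For $y\ge0$, comparing $h$ with its translates through \eqref{order} gives
$$\delta y-1\le\bar h_t(x+y)-\bar h_t(x)\le(1-\delta)y+1 .$$
Lemma \ref{lemspeed} with $\varphi=h_0$, the Markov property and \eqref{order} give $|\bar h_{t+s}-\bar h_t|\le Cs+C\log L$. Hence, along a subsequence, $L^{-1}\bar h_{Lt}(\lfloor Lx\rfloor)$ converges locally uniformly to a Lipschitz function $u$. It satisfies $u(0,\cdot)=u_0$ and $\delta\le\partial_xu\le1-\delta$.

We show that $u$ is a subsolution. Let $u-\Phi$ have a maximum at $(t_0,x_0)$, which we may assume to be strict modulo $1$ in $x$. Note that $\partial_x\Phi(t_0,x_0)\in[\delta,1-\delta]$. Put $\varphi_t=(\Phi(t/L,\cdot))_L$. There are points $(t_L,x_L)$ with $(t_L,x_L)/L\to(t_0,x_0)$ at which $\bar h_t(x)-\varphi_t(x)$ attains its maximum $\Lambda$ over $x\in\Z$ and $t/L$ near $t_0$.

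Take $\ell=\lfloor L^{1-4\ep}\rfloor$ and $s=t_L-\tau$. Let $\xi=\|h_s-\bar h_s\|_\infty$, so that $h_s\le\varphi_s+\Lambda+\xi$. We have $|\Delta\varphi_s|\le C/L\le\ell^{-1}M^{-2}$ for large $L$. So we can condition on $h_s$ and apply Proposition \ref{propstep}, centered at $x_L$, to $\varphi_s+\Lambda+\xi$. We take for $p$ a point of $\ell^{-1}\Z$ nearest to $\varphi_s(x_L+1)-\varphi_s(x_L)$. This yields
$$\varphi_{t_L}(x_L)+\Lambda=\bar h_{t_L}(x_L)\le\varphi_s(x_L)+\Lambda+\EE\xi+\tau v_\ell(p,E+F_0+2\zeta)+C\zeta\tau .$$
By Proposition \ref{propflat}, $\EE\xi\le CL^{1-10\ep}=o(\tau)$. Also $p\to\partial_x\Phi(t_0,x_0)$, and $F_0\to\I[\Phi](t_0,x_0)$ by \eqref{riemann}. Dividing by $\tau$ and using \eqref{vpm}, we obtain the subsolution inequality.

The symmetry $h\mapsto-h(-\,\cdot)$ shows that $u$ is also a supersolution. By Proposition \ref{propcomp}, $u$ is the unique solution, and the whole sequence converges. Proposition \ref{propflat} then gives convergence in probability at each fixed time, uniformly in space.

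To make the convergence uniform in time, fix $\alpha\in(0,1)$. Mollifying any height function $h$ at scale $\alpha L$ gives a function $\varphi$ with $|\varphi-h|\le\alpha L$ and $|\J\varphi|\le C/\alpha$. By Lemma \ref{lemspeed}, for each $t$, with probability tending to $1$,
$$\|h_{t+s}-h_t\|_\infty\le3\alpha L+C_\alpha s\qquad\text{for all }s\ge0 .$$
It remains to apply this at the points of a sufficiently fine macroscopic time grid.

\subsection{General data}
Any $u_0\in\mathcal U$ is a uniform limit of functions $u_0^n\in\mathcal U\cap C^2$ with $0<(u_0^n)'<1$: mollify, and take a convex combination with $\bar\rho x$. Let $u^n$ be the corresponding solutions, and let $h^n$ be the processes started from $\lfloor(u_0^n)_L\rfloor$ with the noise of $h$. By \eqref{order},
$$\limsup_{L\to\infty}\,\sup_t\,L^{-1}\|h_t-h_t^n\|_\infty\le\|u_0-u_0^n\|_\infty .$$
By Proposition \ref{propcomp}, $u^n$ converges uniformly to some $u$. It is a solution of \eqref{limit}, by the semicontinuity of $v^\pm$, and it is the only one. The convergence of $h$ to $u$ follows from that of $h^n$ to $u^n$.
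\qed

\section{Proofs of Lemmas \ref{lemint}, \ref{lemprop} and \ref{lemdilute}}\label{seclemmas}

\subsection{Proof of Lemma \ref{lemint}}
By symmetry it is enough to treat $c^+$. If $b<1$, the claim follows from \eqref{kolm} with any $q\in(b,1)$. Assume that $b\ge1$. Write $F=\J h$, which has mean zero, and let $S$ be as in Lemma \ref{lemkerov}.

\medskip
\noindent\emph{Step 1: the obstacle problem.}
For $k>0$ define
$$\mathcal E_k(F):=\max\Big\{\sum_x\Big((F-k)g+\frac12\,g\,\J g\Big)(x)\ :\ g:\Z_L\to[0,\infty)\Big\}\ge0 .$$
The maximum is attained, because $\J$ is negative definite on functions of mean zero and $k>0$. A maximizer satisfies $F+\J g\le k$, with equality where $g>0$. It vanishes somewhere, since otherwise summing over $x$ would give $0=kL$. Also $\mathcal E_k(F)=0$ if $F\le k$.

Let $g,g'$ be maximizers for $(F,k)$ and $(F',k')$. If $F'-k'\le F-k$, then $g'\le g$. Indeed, at a positive maximum of $g'-g$ we would have $\J(g'-g)\ge0$. The periodized kernel is positive, so $g'-g$ would be a positive constant, whereas $g'$ vanishes somewhere.

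\medskip
\noindent\emph{Step 2: the effect of one jump.}
Let $k>J_0$. A move $h(x)\to h(x)\pm1$ changes $F$ into some $F'$ with $|F'-F|\le J_0$. Let $g'$ be the maximizer for $(F',k)$, and let $\bar g$ be the maximizer for $(F,k-J_0)$. Then $g'\le\bar g$, and $\bar g$ does not depend on $x$. Using $g'$ as a competitor for $F$, we get
$$D_x^\pm:=\mathcal E_k(F')-\mathcal E_k(F)\le\sum_y(F'-F)(y)\,g'(y)=\pm\J g'(x).$$
The optimality conditions for $g'$ give
\begin{equation}\label{jump1}
D_x^-\le(F(x)+J_0-k)_+,\qquad D_x^+\le k+J_0-F(x).
\end{equation}
We also have
\begin{equation}\label{jump2}
D_x^+\le(\J\bar g(x))_++2J_0\one\{\bar g(x)>0\}.
\end{equation}
If $\bar g(x)=0$, this follows from $0\le g'\le\bar g$. If $\bar g(x)>0$, it follows from \eqref{jump1} and $\J\bar g(x)=k-J_0-F(x)$.

Let $U=\{\bar g>0\}$. The function $\J\bar g$ has sum zero, is non-negative outside $U$, and equals $k-J_0-F$ on $U$. Hence
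$$\sum_x(\J\bar g)_+\le\sum_x(F-k+J_0)_+,\qquad\sum_{x\in U}(F-k+J_0)\ge0 .$$
The second inequality implies that $|U|\le\sum_x(F-k+J_0+1)_+$. We use \eqref{jump1} at the sites where $F>k+J_0$, and \eqref{jump2} at the others. This gives
\begin{equation}\label{level}
\sum_{x\in S}e^{bF}D_x^+\le-\sum_{x\in S}e^{bF}(F-k-J_0)_++C_be^{bk}\sum_x(F-k+J_0+1)_+ .
\end{equation}

\medskip
\noindent\emph{Step 3: the Lyapunov function.}
For $\delta\in(0,1)$, let $q=b+\delta$, $k_0=K+J_0+1$ and
$$\Psi(h):=\int_{k_0}^\infty e^{\delta k}\,\mathcal E_k(\J h)\,dk .$$
Then $\Psi$ is finite and non-negative, and $\Psi(h_0)=0$. We will use the identity $\int_\R e^{sk}(y-k)_+\,dk=s^{-2}e^{sy}$ for $s>0$.

Since $c^-\le Ce^{-bF}$ and $\delta<b$, \eqref{jump1} shows that the downward moves contribute at most $C_\delta L$ to $\LL\Psi$. By \eqref{level}, the upward moves contribute at most $2^{-b}e^{bE}$ times
$$-\frac{e^{-J_0}}{\delta^2}\sum_{x\in S}e^{qF}+C_\delta\sum_{x\in S}e^{bF}(1+|F|)+C_b\sum_xe^{qF}.$$
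The middle term accounts for the levels $k<k_0$. It is at most $\sum_Se^{qF}+C_\delta L$. Since $b\ge1$, we have $(q-1)^{-q}\le C_b/\delta$. So by \eqref{riesz}, the last term is at most $C_b\delta^{-1}(L+\sum_Se^{qF})$.

We fix $\delta$ so small, depending only on $b$, that the term of order $\delta^{-2}$ dominates. Then
$$\LL\Psi\le-c\sum_{x\in S}e^{qF(x)}+CL .$$
Dynkin's formula proves the lemma with $\theta=\delta/b$.
\qed

\subsection{Proof of Lemma \ref{lemprop}}
Let $\psi=g-g'$, $R=\lfloor\ell/10\rfloor$ and $\alpha=\zeta/(8\log\ell)$. The function $\psi_t$ is $\ell$-periodic and $1$-Lipschitz, and $\psi_t\le m$ by \eqref{order}. For $1\le k\le m$, define the \emph{front}
$$X_k(t):=\min\big(\{R\}\cup\{|x|:\ \psi_s(x)\ge k\text{ for some }s\le t\}\big).$$
It starts at $R$, is non-increasing in $t$, and is non-decreasing in $k$. Call each decrease of a front a \emph{hop}. We only consider the hops that land in $[0,R/2]$ by time $\tau$. A front that reaches $0$ makes such hops of total length at least $R/2$. Hence
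\begin{equation}\label{hops}
\tfrac R2\,\psi_\tau(0)_+\le\text{the total length of these hops}.
\end{equation}

\medskip
\noindent\emph{Step 1: each hop has a cause.}
Suppose that $X_k$ hops from $|x|+w$ to $|x|$ at time $t$, because $\psi(x)$ jumps from $k-1$ to $k$. We claim that there is a site $z$ with
\begin{equation}\label{cause}
d:=|z-x|\ge w,\qquad\psi_{t-}(z)\ge k-1+\alpha d .
\end{equation}
Indeed, just before the jump $\psi\le k-1$ at distance less than $w$ from $x$. If the claim failed, we would have $\psi(x\pm1)\le k-1$. By periodicity we would also have $\psi(x+y)-\psi(x)\le\alpha\min(|y|,\ell)$ for all $y$. Then $\J\psi(x)\le8\alpha\log\ell=\zeta$. Lemma \ref{lemorder}, applied to $g$ and $g'+k-1$, would forbid the jump.

Fix one such $z$ for each hop. Note that $d\le m/\alpha\le R/8$ for large $\ell$.

\medskip
\noindent\emph{Step 2: a sparse set.}
Let $\Sigma_t$ be the set of $y\in\Z\cap[-R,R]$ with the following property: for some $r\ge1$, at least $\alpha r/24$ of the $m$ fronts $X_k(t-)$ lie within distance $r$ of $|y|$. This set is predictable. By the weak $(1,1)$ bound for the Hardy--Littlewood maximal function, $|\Sigma_t|\le Cm/\alpha$.

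Call a pair $(y,k)$ \emph{counted} if $\psi(y)$ first reaches $k$ at a time $s\le\tau$ with $y\in\Sigma_s$. Let $\mathcal N_k$ be the number of counted pairs of level $k$, and let $\mathcal N=\sum_{k\ge1}\mathcal N_k$. Distinct counted pairs come from distinct jumps of $g$ or $g'$ in the sparse set. So H\"older's inequality and Lemma \ref{lemint} give
\begin{equation}\label{count}
\EE\mathcal N\le C(\ell\tau)^{1-\gamma}\Big(\frac{m\tau}\alpha\Big)^\gamma\le C\ell\tau\,(\alpha M)^{-\gamma}.
\end{equation}

\medskip
\noindent\emph{Step 3: charging the hops.}
If $d\le8/\alpha$, then $w\le8/\alpha$. The pair $(x,k)$ is then counted, because $X_k(t-)$ is within distance $w$ of $|x|$. Such hops have total length at most $8\mathcal N/\alpha$.

Let now $d>8/\alpha$. Take the power of two $D$ with $D\le d<2D$, and let $n=\lfloor\alpha D/4\rfloor$. Then $n\ge1$ and $n\ge\alpha D/8$. Let $|y-z|\le n$. By \eqref{cause} and the Lipschitz bound,
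$$\psi_{t-}(y)\ge k-1+3n\ge k+n .$$
Also $|y-x|<3D$, and so $|y|<R$. Let $s<t$ be the first time at which $\psi(y)=k+n$. For $k\le k'<k+n$ we have
$$|x|<X_k(t-)\le X_{k'}(s-)\le|y| .$$
Thus at least $n\ge\alpha(3D)/24$ fronts lie within distance $3D$ of $|y|$, and the pair $(y,k+n)$ is counted. The hop therefore produces at least $\alpha D/4$ counted pairs $(y,k+n)$ with $\big||y|-|x|\big|<3D$.

Fix $k$ and $D$, and hence $n$. Group the corresponding hops according to the interval $[jD,(j+1)D)$ in which they land. The hops of one front cover disjoint intervals, and those considered have length less than $2D$. So each group has total length at most $3D$. Each counted pair is produced by at most $7$ groups. The total length of these hops is thus at most $84\,\mathcal N_{k+n}/\alpha$.

We sum over $k$ and over the $O(\log\ell)$ values of $D$. By \eqref{hops} and \eqref{count},
$$\EE\psi_\tau(0)_+\le\frac{C\log\ell}{\alpha\ell}\,\EE\mathcal N\le C\tau\alpha^{-2}M^{-\gamma}\log\ell\le C\tau\zeta^2\log^3\ell .$$
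This is at most $\zeta\tau$ for large $\ell$.
\qed

\subsection{Proof of Lemma \ref{lemdilute}}
Label the particles in increasing order by $X_i$, $i\in\Z$, with $X_{i+N}=X_i+L$. By Euler's product, particle $i$ jumps by $\pm1$ at rate $e^{\mp bE}(r_i^\pm)^b$, where
$$r_i^\pm=\prod_{j\ge1}\Big(1\pm\frac1{X_i-X_{i-j}}\Big)\Big(1\mp\frac1{X_{i+j}-X_i}\Big).$$
Let $a=1/p$, $\nu=a^{-1/4}$ and $Y_i=X_i-ia$. Define
$$Z=\sum_{i=1}^Ne^{\nu Y_i},\qquad W_i=\sum_{j\ne0}j^{-2}e^{\nu(Y_{i+j}-Y_i)},\qquad T_i=\nu^{-1}\log W_i .$$
Then $\sum_{i=1}^Ne^{\nu Y_i}W_i=\frac{\pi^2}3Z$. Moreover $Y_{i\pm j}-Y_i\le T_i+2a^{1/4}\log j$ for $j\ge1$. So whenever $T_i\le\sqrt{aj}$,
\begin{equation}\label{gaps}
X_i-X_{i-j}\ge aj-3\sqrt{aj},\qquad X_{i+j}-X_i\le aj+3\sqrt{aj}.
\end{equation}

If $T_i\le\sqrt a$, then \eqref{gaps} holds for all $j$. It gives $r_i^+\le1+Ca^{-3/2}$ and $r_i^-\ge1-Ca^{-3/2}$.

If $T_i>\sqrt a$, then $\log W_i>a^{1/4}$. We use \eqref{gaps} for $j>T_i^2$, and $X_i-X_{i-j}\ge j$ for the other $j$. This gives $r_i^+\le CT_i^2\le C(\log W_i)^4$, and so $1+(r_i^+)^b=o(1)W_i$ as $p\to0$.

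In both cases,
$$(r_i^+)^b\le1+o(1)(1+W_i),\qquad(r_i^-)^b\ge1-o(1)(1+W_i).$$
Since $\nu\to0$, it follows that $\LL Z\le\nu\,(-2\sinh(bE)+o(1))\,Z$. Now $\nu\,\EE Y_1(t)\le\log\EE Z_t$, and the asymptotic mean velocity of a particle is $-v_L/p$. Hence $v_L/p\ge2\sinh(bE)-o(1)$. The reverse inequality follows from \eqref{sym}.
\qed

\end{document}
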